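# Tangent cones and conical asymptotics of singular cscK metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the local geometry of constant scalar curvature Kähler (cscK) metrics on compact Kähler varieties with arbitrary log terminal singularities. The metric completion is homeomorphic to the variety. At every point there is a unique tangent cone. It is Ricci-flat, and for algebraic singularities it depends only on the germ. If the germ is biholomorphic to a Calabi–Yau cone with smooth link, the metric is asymptotic to that cone at a polynomial rate. The asymptotic hypothesis in the gluing theorem of Arezzo and Spotti is therefore automatic.

## 1. Introduction

Let $X$ be a connected compact normal Kähler space of dimension $n\ge2$ with klt singularities. Let $M=X^{\rm reg}$, and let $\omega_X$ be a Kähler form. Fix an adapted measure $\mu$. Locally $\mu$ is a smooth positive multiple of $|\Omega|^{2/m}$, where $\Omega$ generates $mK_X$. Its Ricci form $\theta$ is smooth on $X$.

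Call $\omega=\omega_X+i\partial\bar\partial\varphi$ *admissible* if it is a smooth Kähler metric $g$ on $M$ and both $\varphi$ and
$$F=\log(\omega^n/\mu)$$
are bounded. A *singular cscK metric* is an admissible $\omega$ for which $S=\operatorname{tr}_\omega\operatorname{Ric}\omega$ is constant.

Some authors omit the bound on $F$ from the definition; here it is a standing hypothesis. It holds for singular Kähler–Einstein metrics, for the conically singular metrics of [AS], and for the cscK metrics given by the general existence theorem of [Liu] (see Theorem 3.1 there).

### Previous results

Arezzo and Spotti [AS] constructed cscK metrics on crepant resolutions, assuming that the singular metric is polynomially asymptotic to Calabi–Yau cones. They singled out the determination of these asymptotics as the missing step.

For **Kähler–Einstein** metrics much is now known.

- Donaldson–Sun [DS] proved that tangent cones of polarized limits of smooth metrics are unique and algebraic. Li–Xu and Li–Wang–Xu [LX, LWX] showed that they depend only on the germ.
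- Hein–Sun [HS] proved conical asymptotics for a class of smoothable Calabi–Yau varieties. This was extended by Chiu–Székelyhidi [CS] and Zhang [Zh].
- After work of Székelyhidi [Sz], Guo–Song–Sturm [GSS] proved that singular Kähler metrics with Ricci curvature bounded below define RCD spaces homeomorphic to $X$.

All these results use a lower Ricci bound.

For **cscK** metrics, existence follows from coercivity of the Mabuchi functional. This was proved under hypotheses on the singularities in [PTT, BJT, PT], and for all polarized klt varieties in [Liu]. Much less is known about the geometry.

- Diameter bounds and Sobolev inequalities hold by [GPSS].
- Klemmensen [Kl] proved conical asymptotics, assuming that the metric is uniformly equivalent to the cone metric.
- Fong–Liu [FL] proved Schwarz and gradient estimates for smooth cscK metrics near the canonical class, whose limit is twisted Kähler–Einstein.

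### New results

In Theorems A–C, $\omega$ is any singular cscK metric on $X$.

**Theorem A.**

1. $\omega\ge c\,\omega_X$ for some $c>0$, and $|\nabla F|_g$ and $|\nabla\varphi|_g$ are bounded.
2. There is a bounded $w\in C^\infty(M)$ such that, for all small $\varepsilon>0$, the completion of $(M,e^{-2\varepsilon w}g,e^{-2\varepsilon w}\mathrm{vol}_g)$ is an $\mathrm{RCD}(-C/\varepsilon,\,2n+C\varepsilon)$ space.
3. The identity of $M$ extends to a homeomorphism from the completion of $(M,g)$ to $X$. Balls of radius $r\le1$ have volume comparable to $r^{2n}$.

**Theorem B.** At every $x\in X$ the metric tangent cone is unique. It is a Ricci-flat Kähler cone, whose underlying space is a normal affine klt variety $V$. The order of vanishing
$$v(f)=\lim_{r\to0}\frac{\log\sup_{B(x,r)}|f|}{\log r}$$
is a valuation on $\mathcal O_{X,x}$. The variety $W=\operatorname{Spec}\operatorname{gr}_v\mathcal O_{X,x}$ is a K-semistable Fano cone, and $V$ is its K-polystable degeneration.

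Suppose the germ is algebraic, for example $X$ is projective or $x$ is an isolated singularity. Then $v$ minimizes the normalized volume, and the tangent cone depends only on the germ.

**Theorem C.** Suppose $(X,x)$ is biholomorphic to the germ at the vertex of a Ricci-flat Kähler cone $(\mathcal C,\omega_{\mathcal C})$ with smooth link and radius function $\rho$. Then there are $\alpha=\alpha(\mathcal C)>0$ and a biholomorphism of germs $\Phi:(\mathcal C,o)\to(X,x)$ such that
$$\Phi^*\omega=\omega_{\mathcal C}+i\partial\bar\partial\psi,\qquad|\nabla^k\psi|=O(\rho^{2+\alpha-k})\quad\text{for all }k\ge0 .$$

Combining Theorem C with [Liu] and [AS, Theorem 1.1] gives the following.

**Corollary D.** Let $(X,L)$ be a polarized variety whose singularities are isolated and biholomorphic to vertices of Calabi–Yau cones. If the Mabuchi functional is coercive modulo $\operatorname{Aut}_0(X)$, then $c_1(L)$ contains a conically singular cscK metric in the sense of [AS].

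Suppose also that $n\ge3$, that $\operatorname{Aut}(X)$ is discrete, and that the cones have asymptotically conical Calabi–Yau resolutions of rate $-2n$ that are $i\partial\bar\partial$-exact at infinity. Then this metric is a Gromov–Hausdorff limit of smooth cscK metrics on a crepant resolution.

By [FHX], the coercivity hypothesis is equivalent to a uniform K-stability condition. Some hypothesis on the germ is needed in Theorem C, even for Einstein metrics [Zh].

### Method

We do not prove a lower Ricci bound. Instead we construct a bounded function $w$ with
$$\Delta w\ge c\,(|\operatorname{Ric}|^2+|\nabla w|^2)-C. \tag{1.1}$$
It comes from an identity of Chen–Cheng [CC], applied to local Ricci potentials. The main difficulty is to justify estimates across the singular set, where nothing is known beforehand about the derivatives of $\omega$. For this we use two different approximations of $\omega$. The corresponding a priori estimates on smooth manifolds are those of [CC, FL].

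The conformal change in Theorem A is an idea of Carron–Mondello–Tewodrose [CMT]. Sections 5–7 adapt ideas of [DS, LS, Sz, HS, CS]. Their theorems do not apply to our metrics, so we give the arguments.

## 2. Conventions and quoted results

We write $\Delta=\operatorname{tr}_\omega i\partial\bar\partial=\frac12\Delta_g$. The spaces $L^p$ and $H^1=\{f: f,\nabla f\in L^2\}$ refer to $(M,g)$. A Kähler cone has form $i\partial\bar\partial(\rho^2/2)$, Reeb field $\xi=J\rho\partial_\rho$, and dilations $D_\lambda$. Fix $A$ with $-A\omega_X\le\theta\le A\omega_X$, and put $\tau=\operatorname{tr}_\omega\omega_X$. The cscK equation is
$$\Delta F=\operatorname{tr}_\omega\theta-S .$$

**(Q1)** [GPSS; GSS, §2]. For an admissible metric there are cutoffs $\eta_l\in C_c^\infty(M)$ exhausting $M$ with $\|\nabla\eta_l\|_2\to0$. Hence $C_c^\infty(M)$ is dense in $H^1$. There is a Sobolev embedding $H^1\subset L^{2\gamma}$ with $\gamma>1$. The embedding $H^1\subset L^2$ is compact, and the metric completion $\hat X$ is compact.

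**(Q2)** [EGZ; BBEGZ, Appendix B; GZ]. Let $\chi$ be a Kähler form, and let $\psi$ be bounded, quasi-psh and smooth on $M$. For $\kappa\ge0$ the equation $(\chi+i\partial\bar\partial\phi)^n=e^{\kappa\phi-\psi}\mu$ has a bounded solution that is smooth on $M$, provided the masses agree when $\kappa=0$. The comparison principle holds. For $\kappa=0$, normalized solutions converge uniformly if their densities are uniformly bounded and converge in $L^1(\mu)$.

**(Q3)** [CCHSTT, Theorem 1.2; GSS, Theorems 1.1 and 1.2]. Let $\omega'$ be admissible, in any Kähler class, with $\operatorname{Ric}\omega'\ge-C\omega'$ or $\operatorname{Ric}\omega'\ge-C\omega_X$ on $M$. Then $\omega'\ge c\,\omega_X$, and its completion is a noncollapsed $\mathrm{RCD}(K,2n)$ space for some $K$.

**(Q4)** We use the basic theory of $\mathrm{RCD}(K,N)$ spaces [EKS, GMS, AH]: Bishop–Gromov, local Poincaré and Sobolev inequalities, gradient and $L^2$ Hessian estimates, and stability of the spaces, of harmonic functions and of spectra. We also use the following.

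- Volume cones are metric cones. In a noncollapsed space, a ball of almost Euclidean volume is Gromov–Hausdorff almost Euclidean, and the set of points where no tangent cone splits off $\mathbb R^{k+1}$ has dimension at most $k$ [DG].
- If the measure is absolutely continuous with respect to $\mathcal H^N$, it is a constant multiple of $\mathcal H^N$ [BGHZ].
- If $\mathrm{RCD}(-o(1),N)$ spaces converge to $\mathbb R^k$, the coordinates are limits of uniformly Lipschitz harmonic functions $b^a$ with $\langle\nabla b^a,\nabla b^{a'}\rangle\to\delta_{aa'}$ in $L^1_{\rm loc}$ and $\nabla^2b^a\to0$ in $L^2_{\rm loc}$ [BNS].

**(Q5)** A *Fano cone* $(V,\xi)$ is a normal affine klt variety with a torus action and a Reeb field $\xi$ that grades its coordinate ring positively.

- (a) Suppose it carries a Ricci-flat Kähler cone metric with locally bounded potential. Then it is K-polystable, $\operatorname{Aut}(V,\xi)$ is reductive, the metric is unique up to $\operatorname{Aut}(V,\xi)$, and the weights of $\xi$ are algebraic numbers [DS, II, Appendix; BWN; Li; LWX].
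- (b) It is K-semistable if and only if $\mathrm{wt}_\xi$ minimizes the normalized volume. In that case it has a unique K-polystable special degeneration [LX, LWX].
- (c) On an algebraic klt germ, a quasi-monomial valuation that induces a degeneration to a K-semistable Fano cone is a minimizer [LX]. Minimizers are unique up to scaling [XZ]. The minimum $\widehat{\rm vol}$ is lower semicontinuous in $\mathbb Q$-Gorenstein families [BL].

**(Q6)** [HS, Theorem 2.14]. On a Calabi–Yau cone with smooth link, a homogeneous harmonic function of degree in $[0,2)$ is pluriharmonic. One of degree $2$ is the sum of a pluriharmonic function and a $\xi$-invariant function whose gradient is real holomorphic.

Call $P\ge0$ *form-bounded* if $\int Pa^2\le C\|a\|_{H^1}^2$ for all $a\in C_c^\infty(M)$, and hence for all $a\in H^1$.

**Lemma 2.1.** If $f\in C^\infty(M)$ is bounded and $\Delta f\ge P-C$ with $P\ge0$, then $P+|\nabla f|^2$ is form-bounded. The same holds on an open set, for test functions supported there.

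*Proof.* Multiply $\Delta e^f\ge c(P+|\nabla f|^2)-C$ by $a^2$, integrate by parts, and absorb the term $C|a||\nabla a||\nabla f|$. ∎

## 3. Estimates across the singular set

### Integrability of the trace

**Proposition 3.1.** $\tau\in L^p$ for all $p<\infty$.

*Proof.* **Step 1: approximation.** We run the continuity equation of La Nave–Tian [LT] starting from $\omega$. For small $t>0$, use (Q2) to solve
$$\omega_t=\omega_X-t\theta+i\partial\bar\partial\varphi_t,\qquad\omega_t^n=e^{F_t}\mu,\qquad F_t=(\varphi_t-\varphi)/t .$$
Then $\operatorname{Ric}\omega_t=(\omega-\omega_t)/t$. By (Q3), $\tau_t=\operatorname{tr}_{\omega_t}\omega_X$ is bounded for each fixed $t$.

Put $G=F_t-F=\log(\omega_t^n/\omega^n)$. Since $\log\det\le\operatorname{tr}-n$,
$$G\le\operatorname{tr}_\omega\omega_t-n=t(\Delta F_t-\operatorname{tr}_\omega\theta)=t\Delta G-tS .$$
The function $G$ is bounded. Testing with $\eta_l^2(G+tS)_+$ therefore gives $G\le-tS$. Consequently
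$$S(\omega_t)=\frac{\operatorname{tr}_{\omega_t}\omega-n}{t}\ge-\frac Gt\ge S. \tag{3.1}$$
For a large constant $C$ independent of $t$, the function $(1-At)\varphi-Ct$ is a subsolution, because its form dominates $(1-At)\omega$. Hence $F_t\ge-A\varphi-C$. So $F_t$ and $\varphi_t$ are uniformly bounded.

**Step 2: convergence.** For cohomological reasons, $\int e^G\omega^n\to\int\omega^n$ and $\int(\operatorname{tr}_\omega\omega_t-n)\omega^n\to0$. Since $-C\le G\le-tS$, we get $G\to0$ in $L^1$. If $\lambda_i$ are the eigenvalues of $\omega_t$ with respect to $\omega$, it follows that $\sum(\lambda_i-1-\log\lambda_i)\to0$ in $L^1$. Thus $\omega_t\to\omega$ almost everywhere along a subsequence. By Fatou's lemma it suffices to bound $\int\tau_t^p\,d\mu$ uniformly.

**Step 3: the uniform bound.** In this step all operators refer to $\omega_t$. Let $\sigma$ be the differential of a local embedding of $X$ into an ambient Kähler manifold inducing $\omega_X$, so that $|\sigma|^2=\tau_t$. Put $T=\omega_X/\tau_t$ and $\Gamma=|(\nabla\sigma)^\perp|^2/|\sigma|^2$, where $\perp$ denotes the component orthogonal to $\sigma$. The Chern–Lu formula gives
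$$\Delta\log\tau_t\ge\Gamma+\langle\operatorname{Ric}\omega_t,T\rangle-C\tau_t .$$
We have $|T|\le1$ and $\nabla_kT_{i\bar j}=\langle(\nabla_k\sigma)^\perp_i,\sigma_j\rangle/|\sigma|^2$. So $|\nabla T|^2\le C\Gamma$, and
$$\langle i\partial\bar\partial F_t,T\rangle=\operatorname{div}Z+O(\Gamma^{1/2}|\nabla F_t|),\qquad|Z|\le C|\nabla F_t|,$$
where the vector field $Z$ is a contraction of $T$ with $\nabla F_t$. Since $\operatorname{Ric}\omega_t=\theta-i\partial\bar\partial F_t$, we obtain
$$\Delta\log\tau_t+\operatorname{div}Z\ge-C(\tau_t+|\nabla F_t|^2).$$
By (3.1), $\Delta e^{-F_t}\ge c|\nabla F_t|^2-C\tau_t-C$. Also $-\Delta\varphi_t\ge\tau_t/2-n$.

Given $p\ge1$, choose $K$ and then $K'$ large, independently of $t$. The function $Q=\log\tau_t+Ke^{-F_t}-K'\varphi_t$ then satisfies
$$\Delta Q+\operatorname{div}Z\ge2p|Z|^2+\tau_t-C_p .$$
Multiply by $\eta^2e^{pQ}$ with $\eta\in C_c^\infty(M)$ and integrate by parts. Cauchy–Schwarz gives
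$$\int\eta^2e^{pQ}(\tau_t-C_p)\le2\int e^{pQ}|\nabla\eta|^2 .$$
Since $e^{pQ}$ is bounded, the right side tends to zero along the cutoffs (Q1) for $\omega_t$. As $e^Q$ is uniformly comparable to $\tau_t$, we get $\int\tau_t^{p+1}\le C_p\int\tau_t^p$. Hölder's inequality finishes the proof. ∎

### Square integrability of Hessians

Put $\Psi=F-A\varphi$ and $\nu=e^{-\Psi}\omega^n=e^{A\varphi}\mu$. Then $\operatorname{Ric}\nu=\theta+A\omega_X-A\omega\ge-A\omega$. Define
$$\Box f=-\bar\partial^*_\nu\bar\partial f=\Delta f-g^{i\bar j}\Psi_if_{\bar j}.$$

**Lemma 3.2.** Let $f\in H^1\cap C^\infty(M)$. If $\Box f\in L^2$, then $f_{\bar i\bar j}\in L^2$. If $\Delta f\in L^2$, then $f_{i\bar j}\in L^2$.

*Proof.* Solve $\omega_l^n=e^{F_l}\mu$, where $\omega_l=\omega_X+i\partial\bar\partial\varphi_l$ and $F_l=\eta_lF+c_l$ with normalizing constants $c_l\to0$. By (Q2), $\varphi_l\to\varphi$ uniformly. On each compact subset of $M$ we eventually have $\omega_l^n=e^{c_l}\omega^n$. Savin's small perturbation theorem [Sa] then gives smooth convergence there.

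Since $\operatorname{Ric}\omega_l\ge-C_l\omega_X$, (Q3) applies. In particular $\varphi_l$ has bounded Laplacian, and hence bounded gradient. Define $\Psi_l,\nu_l,\Box_l$ as above. Then $|\nabla\Psi_l|$ is bounded for each $l$.

For complex-valued $h$ in the domain of the Laplacian of $\omega_l$, we claim that
$$\int|h_{\bar i\bar j}|^2d\nu_l\le\int\big(|\Box_lh|^2+A|\bar\partial h|^2\big)d\nu_l,\qquad\int|h_{i\bar j}|^2\omega_l^n\le\int|\Delta_lh|^2\omega_l^n. \tag{3.2}$$
These are the usual Bochner–Kodaira formulas. They come from integrating the divergence of a vector field of size at most $C_l|\nabla h|(|\nabla^2h|+|\nabla h|)$. If $h$ is a finite sum of eigenfunctions, then $\nabla h\in L^\infty$ and $\nabla^2h\in L^2$. The field is then in $L^2$ with integrable divergence, and (Q1) justifies the integration. The general case follows by density in the graph norm.

Now solve $h_l-\Box_lh_l=f-\Box f$ in $H^1(\omega_l)$ by Lax–Milgram. The form is coercive, uniformly in $l$: Stokes' theorem gives $\int|\partial h|^2\omega_l^n=\int|\bar\partial h|^2\omega_l^n$, and both $\nu_l$ and $\omega_l^n$ are uniformly comparable to $\mu$. Moreover $\Delta_lh_l\in L^2$, so (3.2) bounds $(h_l)_{\bar i\bar j}$ uniformly in $L^2$.

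A subsequence converges smoothly on compact sets to some $h\in H^1(\omega)$ with $h_{\bar i\bar j}\in L^2$ and $h-\Box h=f-\Box f$. By density of $C_c^\infty(M)$, we have $h=f$. The second assertion follows in the same way, using $\Delta_l$. ∎

Let $\mathcal D$ be the space of bounded real $f\in C^\infty(M)$ with $\nabla f\in L^4$ and $\nabla^2f\in L^2$.

**Lemma 3.3.** $\mathcal D$ contains $F$, $\varphi$, and all smooth functions on $X$.

*Proof.* The function $\Delta\Psi=\operatorname{tr}_\omega(\theta+A\omega_X)-S-An$ is bounded below, and lies in $L^2$ by Proposition 3.1. By Lemma 2.1, $|\nabla\Psi|^2$ is form-bounded. In particular $\Psi\in H^1$.

The quadratic gradient terms cancel in
$$\Box e^\Psi=e^\Psi\Delta\Psi .$$
Lemma 3.2 therefore gives $\Psi_{ij}+\Psi_i\Psi_j\in L^2$ and $\Psi_{i\bar j}\in L^2$. In a unitary frame,
$$\partial_i(e^\Psi|\partial\Psi|^2)=e^\Psi\big((\Psi_{ij}+\Psi_i\Psi_j)\Psi_{\bar j}+\Psi_{i\bar j}\Psi_j\big).$$
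Hence $(1+e^\Psi|\partial\Psi|^2)^{1/2}\in H^1$. Inserting this function in the form bound gives $\nabla\Psi\in L^4$. So $\Psi\in\mathcal D$. The same holds with $A+1$ in place of $A$, and thus $F,\varphi\in\mathcal D$.

If $f$ is smooth on $X$, then $|\nabla f|^2+|\Delta f|\le C\tau$. So $\Delta f,\Box f\in L^2$, and Lemma 3.2 applies. ∎

### Pointwise bounds

**Lemma 3.4.** Let $U\subset X$ be open. Suppose $q\ge1$ is smooth on $U\cap M$, with $q\in L^4(U)$, $\nabla q\in L^2(U)$ and $\Delta q\ge-Pq$, where $P^2$ is form-bounded on $U$. Then $q$ is bounded near each point of $U$. If $U=X$, it suffices that $q\in H^1$.

*Proof.* This is Moser iteration. Let $\chi$ be smooth on $X$ and supported in $U$. Put $q_k=\min(q,k)$ and $a=\chi qq_k^{p-1}\in H^1$. By (Q1) we may test with $\chi^2qq_k^{2p-2}$. Using $\int Pa^2\le C\|a\|_{H^1}\|a\|_2$ and the Sobolev inequality, and letting $k\to\infty$, we get
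$$\|\chi q^p\|_{2\gamma}^2\le Cp^4\int(\chi^2+|\nabla\chi|^2)q^{2p}.$$
For cutoffs between ambient balls whose radii differ by $\delta$, we have $|\nabla\chi|^2\le C\delta^{-2}\tau$. Fix $1<\gamma'<\min(\gamma,2)$. By Proposition 3.1 the right side is at most $Cp^4\delta^{-2}\|q^p\|^2_{L^{2\gamma'}(\operatorname{supp}\chi)}$. Now iterate from $p=1$. If $U=X$, take $\chi=1$. ∎

Cover $X$ by small Stein open sets $U$ on which
$$\omega=i\partial\bar\partial u,\qquad\omega^n=e^{F_0}|\Omega|^{2/m}.$$
Both $u-\varphi$ and $F_0-F$ are smooth on $U$. Moreover $\operatorname{Ric}=-i\partial\bar\partial F_0$ and $\Delta F_0=-S$.

**Proof of Theorem A(1) and of (1.1).** Write $f=F_0$ and $w_U=e^{f/2}|\partial f|^2$. Bochner's formula reads
$$\Delta|\partial f|^2=|f_{ij}|^2+|f_{i\bar j}|^2-f_{i\bar j}f_jf_{\bar i}.$$
In $\Delta w_U$ the last term cancels against a cross term, which gives the Chen–Cheng identity
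$$\Delta w_U=E-\tfrac S2w_U,\qquad E=e^{f/2}\big(|f_{ij}+\tfrac12f_if_j|^2+|f_{i\bar j}|^2\big). \tag{3.3}$$
Also $\partial_iw_U=e^{f/2}\big((f_{ij}+\frac12f_if_j)f_{\bar j}+f_{i\bar j}f_j\big)$, so $|\partial w_U|^2\le2w_UE$.

It follows that $q=(1+w_U)^{1/2}$ satisfies $\Delta q\ge-|S|q$. By Lemmas 3.3 and 3.4, $w_U$ is locally bounded on $U$. After shrinking $U$, (3.3) gives
$$\Delta w_U\ge c(|\operatorname{Ric}|^2+|\nabla w_U|^2)-C. \tag{3.4}$$
By Lemma 2.1, $|\operatorname{Ric}|^2$ is form-bounded on $U$.

Let $h$ be $u$, or the real or imaginary part of an ambient holomorphic coordinate. Then $\Delta h$ is constant, so $q=(1+|\nabla h|^2)^{1/2}$ satisfies $\Delta q\ge-C|\operatorname{Ric}|q$. By Lemmas 3.3 and 3.4, $\nabla h$ is locally bounded. This proves Theorem A(1).

Smooth functions on $X$ now have bounded gradient and Laplacian. Choose smooth $\chi_U$ subordinate to a finite cover, with $\sum\chi_U^2=1$. By (3.4) and Cauchy–Schwarz, $w=\sum\chi_U^2w_U$ satisfies (1.1). ∎

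## 4. Comparison geometry

**Proof of Theorem A(2).** Let $\tilde g=e^{2h}g$ and $\tilde{\mathfrak m}=e^{2h}\mathrm{vol}_g$. The Dirichlet energy is unchanged, and the weighted Laplacian is $\tilde L=e^{-2h}\Delta_g$. The conformal change formulas give the Bakry–Émery tensor
$$\widetilde{\operatorname{Ric}}_{2n+\delta}=\operatorname{Ric}_g-(\Delta_gh)g-(2n-2)\Big(1+\frac{2n-2}{\delta}\Big)dh\otimes dh .$$
Take $h=-\varepsilon w$ and $\delta=C'\varepsilon$, with $C'$ large and $\varepsilon$ small. The gradient term in (1.1) absorbs the last term. Hence on $M$,
$$\widetilde{\operatorname{Ric}}_{2n+C'\varepsilon}\ge\big(c\varepsilon|\operatorname{Ric}|^2-|\operatorname{Ric}|-C\varepsilon\big)g\ge-(C/\varepsilon)\tilde g .$$

To pass to the completion we follow Honda [Ho]. The Sobolev-to-Lipschitz property holds because the distance is the length distance of $M$. By (Q1), the Sobolev space of the completion is $H^1$, and $\tilde L$ has discrete spectrum.

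Let $f$ be a real eigenfunction of $\tilde L$. Since $\nabla\Psi$ is bounded, Lemma 3.2 gives $\nabla^2f\in L^2$. Since $|\nabla w|^2$ is form-bounded, $q=(1+|\nabla f|^2_{\tilde g})^{1/2}$ lies in $H^1$. Bochner's inequality for $\tilde L$ gives $\Delta q\ge-Cq$. So $q$ is bounded, by Lemma 3.4.

Thus $|\nabla f|_{\tilde g}^2\in H^1\cap L^\infty$ for every finite sum $f$ of eigenfunctions. By (Q1), the pointwise Bochner inequality for such $f$ can be integrated against any bounded nonnegative function in $H^1$. By density we obtain the condition $\mathrm{BE}(-C/\varepsilon,2n+C'\varepsilon)$. This implies the RCD condition [EKS]. ∎

Let $\Theta(x,r)$ be the volume of $B(x,r)\subset\hat X$ divided by that of the Euclidean $r$-ball. Bishop–Gromov with $\varepsilon=r$ gives $\Theta(x,r)\le(1+Cr)\Theta(x,r')$ for $r/2\le r'\le r$. The errors are summable over dyadic scales, so
$$\Theta(x,r)\le(1+Cr)\,\Theta(x,r')\qquad(0<r'\le r\le r_0). \tag{4.1}$$
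Hence $\Theta(x)=\lim_{r\to0}\Theta(x,r)$ exists. Since $\Theta=1$ on the dense set $M$ and $\hat X$ is compact,
$$c\le\Theta(x,r)\le1+Cr. \tag{4.2}$$

By Theorem A(1), the identity of $M$ extends to a continuous surjection $\pi:\hat X\to X$ with $\pi^{-1}(M)=M$. The potential $u$ is locally Lipschitz on $\pi^{-1}(U)$. The fibres of $\pi$ are connected. Indeed, by normality each point has a nested basis of neighbourhoods $U_k$ with $U_k\cap M$ connected, and the fibre is the intersection of the closures of these sets in $\hat X$.

Let $s$ be a local holomorphic function on $X$. View it as a section of the trivial bundle with metric $1$ or $e^{-u/r^2}$. In the rescaled metric $r^{-2}g$,
$$\sup_{B(y,1/2)}(|s|+|\nabla s|)\le C\|s\|_{L^2(B(y,1))}, \tag{4.3}$$
with $C$ independent of $r\le r_0$. To see this, note that $|s|$ and $|\nabla s|$ are locally bounded by Theorem A(1). They satisfy $\Delta|s|\ge-C|s|$ and $\Delta|\nabla s|\ge-C(1+|\operatorname{Ric}|)|\nabla s|$. The form bound for $|\operatorname{Ric}|^2$ improves under rescaling, and the local Sobolev constants are uniform by Theorem A(2). Caccioppoli's inequality and the iteration in Lemma 3.4, with distance cutoffs, give (4.3).

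## 5. Blow-up limits

A *blow-up limit* is a pointed measured Gromov–Hausdorff limit $Z$ of
$$X_j=(\hat X,\ r_j^{-1}d,\ r_j^{-2n}\mathrm{vol},\ x_j),\qquad r_j\to0.$$
We write $\omega_j=r_j^{-2}\omega$ and pass to subsequences freely.

Taking $\varepsilon=r_j$ shows that $X_j$ is $e^{Cr_j}$-bi-Lipschitz to an $\mathrm{RCD}(-Cr_j,2n+Cr_j)$ space $\tilde X_j$ with the same harmonic functions. So $Z$ is $\mathrm{RCD}(0,2n)$, with volume ratios in $[c,1]$. Tangent cones of $Z$ are again blow-up limits. If $x_j=x$ is fixed, all volume ratios at the base point equal $\Theta(x)$, so $Z$ is a metric cone.

**Lemma 5.1.** The measure of $Z$ is $\mathcal H^{2n}$.

*Proof.* By (Q4) it equals $\kappa\mathcal H^{2n}$ for a constant $\kappa>0$. Passing to a tangent cone at a regular point, we may assume $Z=\mathbb R^{2n}$. Then $\kappa\le1$.

Let $b_j:B(x_j,2)\to\mathbb R^{2n}$ be the harmonic approximations of the identity on $\tilde X_j$ from (Q4), and let $J_j$ be their Jacobians on $M$. Then $|J_j|\to1$ in $L^1$ and $\nabla J_j\to0$ in $L^2$. By the Poincaré inequality, $J_j\to\pm1$ with a single sign. Therefore
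$$\int b_j^*(\chi\,dx)\to\pm\kappa\int\chi\,dx\qquad\text{for }\chi\in C_c^\infty(B_{1/2}).$$
On the other hand, (Q1) gives $\int b_j^*d\beta=0$ for every $(2n-1)$-form $\beta$ compactly supported in $B_{1/2}$. So the signed multiplicity of $b_j$ over $B_{1/2}$ is a constant integer. Hence $\kappa$ is an integer, and $\kappa=1$. ∎

Let $\mathcal S\subset Z$ be the closed set of limits of points of $\hat X\setminus M$.

**Lemma 5.2.** There is $\varepsilon_1>0$ with the following property. Near any $z\in Z\setminus\mathcal S$ of density greater than $1-\varepsilon_1$, the convergence is smooth and the limit is Ricci-flat Kähler.

*Proof.* By (4.1), all small balls near the approximating points lie in $M$ and have volume ratio at least $1-2\varepsilon_1$. On noncollapsed balls of bounded curvature, the equations $\Delta F_0=-S$ and $\operatorname{Ric}=-i\partial\bar\partial F_0$ give bounds on all derivatives in harmonic coordinates. Smooth limits of rescalings are Ricci-flat, because $|\nabla F_0|\to0$ after rescaling.

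If the curvature were unbounded, point selection would therefore produce a complete nonflat Ricci-flat manifold with volume ratios at least $1-2\varepsilon_1$. For small $\varepsilon_1$ this contradicts Anderson's gap lemma [An]. ∎

Call a blow-up limit $(Y,o)$ *good* if it is a cone with vertex $o$, and the convergence is smooth on a dilation-invariant open set $Y^\circ$ whose complement has zero capacity. By the Sobolev-to-Lipschitz property, $Y^\circ$ is then connected and $Y$ is its metric completion.

A holomorphic function on $Y^\circ$ that is locally bounded on $Y$ is harmonic on $Y$. So it is locally Lipschitz and has an expansion into homogeneous terms. Each term is holomorphic, since the leading term is a limit of rescalings. The same holds on balls about $o$. Let $\mathcal R=\bigoplus_d\mathcal R_d$ be the ring spanned by these homogeneous functions, graded by degree.

**Lemma 5.3.** Let $Y$ be good, and suppose $\pi(x_j)$ converges to a point of $U$.

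(a) There are $k\ge1$ and $s_j\in\mathcal O(U)$ with $|s_j|^2e^{-ku/r_j^2}\to e^{-k\rho^2/2}$ locally uniformly. Every $f\in\mathcal R$ is a locally uniform limit of functions $f^j=s_j'/s_j$ with $s'_j\in\mathcal O(U)$.

(b) If $x_j=x$ is fixed, then $u(x)<u(x')$ for every other point $x'$ in the fibre of $\pi$ through $x$.

(c) Let $f=(f_1,\dots,f_n)$ consist of homogeneous elements of $\mathcal R$ whose only common zero is $o$. Suppose $\int_{\{|f|\le1\}}f^*d\mathrm{vol}_{\mathbb C^n}<2\operatorname{vol}(\mathbb B)$, where $\mathbb B$ is the unit ball of $\mathbb C^n$. Then for large $j$, $f^j$ maps a neighbourhood of $\pi(x_j)$ in $X$ biholomorphically onto $\mathbb B$.

*Proof.* (a) Let $L_j$ be the trivial bundle with metric $e^{-u/r_j^2}$. The manifold $U\cap M$ carries a complete Kähler metric. The measure $e^{-F_0}\omega_j^n$ has zero Ricci form and is uniformly comparable to $\omega_j^n$. By Hörmander's estimate [De], every compactly supported smooth section $\sigma$ of $L_j^k$ lies within $L^2$ distance $C\|\bar\partial\sigma\|$ of a holomorphic section, with norms taken in the metric $k\omega_j$. That section extends over $U$ by normality.

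After gauge transformations, $L_j$ converges on $Y^\circ$ to $(\mathcal O,e^{-\rho^2/2})\otimes\mathcal N$, where $\mathcal N$ is a flat unitary bundle. We first show that $\mathcal N$ has finite order.

Choose $\eta\in C_c^\infty(Y^\circ)$ with $\int(|\nabla\eta|^2+|1-\eta|^2)e^{-\rho^2/2}$ small. By Dirichlet's approximation theorem, some power $\mathcal N^k$ has a unit section over $\operatorname{supp}\eta$ with arbitrarily small derivative. Multiply it by $\eta$, dilate by $k^{-1/2}$, and transplant it to $X_j$. Hörmander's estimate and (4.3), whose constants do not depend on $k$, give holomorphic sections of $L_j^k$ of bounded $L^2$ norm and of pointwise norm at least $1/2$ at $x_j$.

Their limit is a holomorphic section of $\mathcal N^k$ whose norm is continuous on $Y$ and nonzero at $o$. Its blow-up at $o$ is a holomorphic section of constant norm, which is parallel. So $\mathcal N^k$ is trivial.

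Now apply the same construction to $\eta f$, for cutoffs with $\int(|\nabla\eta|^2+|1-\eta|^2)|f|^2e^{-k\rho^2/2}\to0$, and take a diagonal sequence. This gives $s_j'$, and $s_j$ when $f=1$. The convergence is locally uniform by (4.3).

(b) The $L^2$ mass of $s_j$ on the unit ball of $X_j$ about $x'$ tends to zero. By (4.3), $|s_j|^2e^{-ku/r_j^2}$ tends to $0$ at $x'$. It tends to $1$ at $x$. Since $s_j(x)=s_j(x')$, we get $u(x)<u(x')$.

(c) Choose $R$ with $|f|>2$ outside $B(o,R-1)$. Then $f^j$ maps $O_j=B(x_j,R)\cap\{|f^j|<1\}$ properly to $\mathbb B$. The fibres of $\pi$ are connected and $f^j$ is constant on them, so $O_j$ is a union of fibres. Hence $\pi(O_j)$ is open in $U$, and $f^j:\pi(O_j)\to\mathbb B$ is a finite holomorphic map.

By smooth convergence on $Y^\circ$ and the uniform Lipschitz bound, its degree is less than $2$ for large $j$. A finite map of degree one from a normal space to $\mathbb B$ is biholomorphic. ∎

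**Lemma 5.4.** There is $\varepsilon_2>0$ such that $\Theta(x)\le1-\varepsilon_2$ for all $x\in\hat X\setminus M$.

*Proof.* Suppose $\Theta(x)>1-\varepsilon_2$, with $\varepsilon_2<\varepsilon_1$ small. We show that $\pi(x)$ is a smooth point.

**Step 1: a good tangent cone.** Let $\|\sigma\|_r^2$ denote the average of $|\sigma|^2$ over $B(x,r)$. For any nonzero holomorphic germ $\sigma$ at $\pi(x)$, a small negative power of $|\sigma|$ is locally $\mu$-integrable, because $X$ is klt. By (4.2) and Jensen's inequality,
$$\|\sigma\|_r\ge cr^D\quad\text{for some }D. \tag{5.1}$$

Take $\sigma$ vanishing on $X\setminus M$. Choose $r_j\to0$ so that $r^{-D-1}\|\sigma\|_r$ attains its maximum over $[r_j,r_0]$ at $r_j$. Then $\sigma_j=\sigma/\|\sigma\|_{r_j}$ converges to a nonzero harmonic function $\sigma_\infty$ on a tangent cone $Y$. After a further blow-up at the vertex and a diagonal argument, we may assume that $\sigma_\infty$ is homogeneous.

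We have $\mathcal S\subset\{\sigma_\infty=0\}$, and all densities of $Y$ exceed $1-\varepsilon_2$. By Lemma 5.2 the convergence is smooth on $Y^\circ=\{\sigma_\infty\ne0\}$.

Fix $R$, and multiply the $\sigma_j$ by a constant so that $|\sigma_j|\le1/2$ on $B(x_j,2R)$. For small $\delta$, the function $\ell=-\log(|\sigma_j|^2+\delta)$ is positive and superharmonic there. So $\int_{B(x_j,R)}|\nabla\log\ell|^2\le C$, independently of $j$ and $\delta$. This bound passes to $Y$. On $Y$, the functions $1-2\log\ell/\log\log(1/\delta)$, truncated to $[0,1]$, vanish near $\{\sigma_\infty=0\}$. As $\delta\to0$ they tend to $1$ on $Y^\circ\cap B(o,R)$, and their energy there tends to zero. So $Y$ is good.

**Step 2: holomorphic coordinates.** For small $\varepsilon_2$, the cone $Y$ is close to $\mathbb R^{2n}$. By spectral convergence of the links, the homogeneous harmonic functions of degree in $(0,3/2)$ span a real space of dimension $2n$. The Killing field $\xi$ acts skew-symmetrically on this space and preserves degrees.

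Let $b$ be a complex eigenvector of degree $d$, with $\xi b=i\kappa b$ and $\kappa\ge0$. It is an eigenfunction of $\bar\partial^*\bar\partial$ for the weight $e^{-\rho^2/2}$, with eigenvalue $\lambda=(d-\kappa)/2<1$. Since $\nabla b\in L^\infty_{\rm loc}$ and $\nabla^2b\in L^2_{\rm loc}$, we may integrate by parts as in (3.2). This gives
$$\|\bar\partial b\|^2=\lambda\|b\|^2,\qquad\lambda^2\|b\|^2\ge\|\bar\partial b\|^2 .$$
So $\lambda=0$. Thus $b$ is holomorphic and $\kappa=d>0$.

We obtain homogeneous $f_1,\dots,f_n\in\mathcal R$ whose real and imaginary parts are orthogonal and have equal norms. Suitably normalized, these converge to Euclidean coordinates as $\varepsilon_2\to0$, locally uniformly and in $H^1_{\rm loc}$, with uniform Lipschitz bounds. Lemma 5.3(c) therefore applies, and $\pi(x)$ is smooth. ∎

**Proposition 5.5.** In every blow-up limit $Z$, the metric regular set is open, the convergence is smooth there, and its complement has dimension at most $2n-3$. In particular, every blow-up limit that is a cone about its base point is good, with $Y^\circ$ its regular set.

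*Proof.* By Lemma 5.4 and (4.1), $\mathcal S$ contains no regular point. Lemma 5.2 gives the first two assertions. By (Q4), it remains to exclude two kinds of blow-up limit: a half-space, and $\mathbb R^{2n-2}\times C_\beta$, where $C_\beta$ is the plane cone of angle $2\pi\beta<2\pi$.

For Lipschitz functions $a,\chi$ on $X_j$ with $\chi$ compactly supported, (Q1) gives $\int da\wedge d\chi\wedge\omega_j^{n-1}=0$. This identity passes to a half-space limit, by smooth convergence in the interior and weak continuity of $da\wedge d\chi$. But it fails there when $a$ is linear and $J\nabla a$ is normal to the boundary.

In the second case the limit is good. The parallel complex structure preserves the splitting, so the limit is $\mathbb C^{n-1}\times C_\beta$, with coordinates $z$ and metric $|z_n|^{2\beta-2}|dz_n|^2$ on the last factor. By Lemma 5.3(c), the approximations $z^j$ are coordinates with image $\mathbb B$. In these coordinates the functions
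$$\log|dz^j_1\wedge\dots\wedge dz_n^j|^2_{\omega_j}+F_0-F_0(x_j)$$
are pluriharmonic on $\mathbb B$ and uniformly bounded above. Away from $\{z_n=0\}$ they converge to $(1-\beta)\log|z_n|^2+\mathrm{const}$. This contradicts Harnack's theorem. ∎

**Proof of Theorem A(3).** Every point of $\hat X$ has a good tangent cone. If $x\ne x'$ lay in one fibre of $\pi$, Lemma 5.3(b) would give both $u(x)<u(x')$ and $u(x')<u(x)$. So $\pi$ is a homeomorphism. The volume bounds are (4.2). ∎

From now on we identify $\hat X$ with $X$.

## 6. Proof of Theorem B

Fix $x$, and a tangent cone $Y=\lim X_j$ at $x$. Put $\Sigma=Y\setminus Y^\circ$.

### Step 1: $Y$ is a Fano cone

First we show that $\mathcal R$ separates points. Letting $j\to\infty$ in the proof of Lemma 5.3 gives Hörmander's estimate on $Y^\circ$ for the weight $e^{-k\rho^2/2}$, with holomorphic functions satisfying (4.3). By dilation this holds for every $k>0$. So the proof of Lemma 5.3(a),(b) applies with $(Y,\rho^2/2)$ in place of $(U,u)$, at any $y\in Y$. It shows that $\rho(y)<\rho(y')$ whenever $y'\ne y$ is not separated from $y$ by $\mathcal R$. By symmetry, no such pair exists.

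Choose finitely many homogeneous functions $f=(f_1,\dots,f_N)$ with generic rank $n$ and with $o$ as their only common zero. The map $f$ is proper and locally Lipschitz. So $f(\Sigma)$ is closed and $\mathcal H^{2n-2}$-null. By Remmert's theorem and Shiffman's extension theorem [Sh], $V=f(Y)$ is analytic of dimension $n$. It is invariant under weighted dilations, so it is algebraic. It is irreducible because $Y^\circ$ is connected.

Outside a closed $\mathcal H^{2n-1}$-null subset of $V$, the map $f$ is a finite covering of a connected manifold. Adding functions that separate one fibre makes the degree one. Every element of $\mathcal R$ is then weakly holomorphic on $V$. Conversely, functions integral over $\mathbb C[V]$ pull back to elements of $\mathcal R$. So $\mathcal R$ is the normalization of $\mathbb C[V]$ and is finitely generated.

We may thus take $V=\operatorname{Spec}\mathcal R$. Then $f:Y\to V$ is a homeomorphism, and it embeds $Y^\circ$ as an open subset of $V^{\rm reg}$.

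Since $F_0$ is Lipschitz, suitable multiples of $\Omega$ converge to a holomorphic section of $mK_{Y^\circ}$ of constant norm. This section and its inverse extend across $f(\Sigma)\cap V^{\rm reg}$. So $mK_V$ is trivial. As volumes are locally finite, $V$ is klt.

Locally on $V^{\rm reg}$, the form $\omega_Y$ dominates a smooth metric, because $f$ is Lipschitz. Its volume form is smooth and positive, so $\omega_Y$ is also bounded above. The current $i\partial\bar\partial\rho^2$ has no mass on an $\mathcal H^{2n-2}$-null set. The Evans–Krylov theorem in the form of [Wa] now shows that $\omega_Y$ is smooth on $V^{\rm reg}$. Hence $Y^\circ=V^{\rm reg}$, and (Q5a) applies to $V$.

### Step 2: the valuation

For a nonzero holomorphic function $f$, put $N_f(r)=\log_2(\|f\|_r/\|f\|_{r/2})$. We claim that for each transcendental $d>0$ there is $r_d>0$, independent of $f$, such that
$$r\le r_d\ \text{ and }\ N_f(r)\le d\quad\Longrightarrow\quad N_f(r/2)<d. \tag{6.1}$$
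Otherwise a limit gives a holomorphic $f$ on the unit ball of some tangent cone, with $\|f\|_{1/2}=1$, $\|f\|_1\le2^d$ and $\|f\|_{1/4}\le2^{-d}$. The homogeneous expansion gives $\|f\|_{1/2}^2\le\|f\|_1\|f\|_{1/4}$, with equality only for homogeneous $f$. So $f$ is homogeneous of degree $d$. This contradicts the algebraicity of the weights in (Q5a).

By (5.1) and (6.1), $N_f$ converges along every sequence $2^{-k}r$ to the finite limit $\lim_{r\to0}\log\|f\|_r/\log r$. By (4.3) this limit is $v(f)$.

Let $P\subset\mathcal O_{X,x}$ be a finite-dimensional space with $v=d$ on $P\setminus0$. Then $N_f(r)\to d$ uniformly in $f\in P\setminus0$ as $r\to0$. The lower bound follows directly from (6.1). The upper bound follows from (6.1) and compactness of the product of the unit sphere of $P$ with one dyadic interval of radii. Consequently, bases of $P$ that are orthonormal at scale $r_j$ subconverge to orthonormal elements of $\mathcal R_d$.

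Since $\mathcal R$ is a domain, this gives $v(ff')=v(f)+v(f')$. So $v$ is a valuation. It also gives $\dim\operatorname{gr}_v^d\le\dim\mathcal R_d$. In particular, $v$ takes values in the discrete set of degrees of $\mathcal R$.

Applying (6.1) with a transcendental number slightly larger than $d$, we get:

$(\ast)$ If holomorphic functions $h_j$ on $B(x,r_j)$ converge uniformly to a nonzero element of $\mathcal R_{\le d}$, then $v(h_j)\le d$ for large $j$.

Lemma 5.3(a) and $(\ast)$ give $\dim\mathcal R_{\le d}\le\dim\mathcal O_{X,x}/\{v>d\}$. Therefore
$$\dim\operatorname{gr}_v^d=\dim\mathcal R_d\quad\text{for all }d. \tag{6.2}$$

### Step 3: $W$ degenerates to $V$

Suppose $\mathcal R$ is generated in degrees at most $D$. Choose lifts $P_d\subset\mathcal O_{X,x}$ of $\operatorname{gr}^d_v$. Let $f=(f_1,\dots,f_N)$ be a union of bases of the $P_d$ with $0<d\le D$. Let $\mathbb G=\prod_d GL(P_d)$. Orthonormalizing in each $P_d$ at scale $r_j$ gives $f^j=g_jf$ with $g_j\in\mathbb G$. By (6.2), $f^j$ subconverges to an embedding $f^\infty$ of $V$ in $\mathbb C^N$.

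Choose monomials in $f^\infty$ that form a basis of $\mathcal R_d$. By $(\ast)$ and (6.2), the same monomials in $f^j$ give a basis of $\operatorname{gr}^d_v$ for large $j$. So the initial forms of $f$ generate $\operatorname{gr}_v$, and they embed $W=\operatorname{Spec}\operatorname{gr}_v$ in $\mathbb C^N$.

Suppose polynomials $p_j$ of weighted degree $d$ vanish on $g_jW$ and converge to $p$. Then $v(p_j(f^j))>d$, so $p(f^\infty)=0$ by $(\ast)$. Together with (6.2), this shows that $g_jW\to V$ in the multigraded Hilbert scheme [HaS].

The stabilizer of $V$ in $\mathbb G$ is $\operatorname{Aut}(V,\xi)$, which is reductive. By Luna's slice theorem, in the form of [Do, Proposition 1], a one-parameter subgroup of $\mathbb G$ degenerates a translate of $W$ to $V$. Let $\mathcal W$ be the resulting equivariant test configuration. Since $V$ is normal, so are $W$ and $\mathcal W$.

### Step 4: identification

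Let $\bar{\mathcal O}$ be the completion of $\mathcal O_{X,x}$ along the filtration defined by $v$. Since $f$ generates $\operatorname{gr}_v$, the composite $\mathbb C[[z]]\to\hat{\mathcal O}_{X,x}\to\bar{\mathcal O}$ is onto. The middle ring is a domain of dimension $n$, and the last ring has dimension $n$ by (6.2). So the second map is an isomorphism. Hence $f$ embeds the germ, and $W$ is its weighted tangent cone.

Replacing $\xi$ by a nearby rational vector in its torus does not change the initial ideal. We thus obtain a flat degeneration $\mathcal X$ of the germ to $W$. It is normal near the vertex, because $W$ is normal. The form $\Omega$ induces a meromorphic section of $mK_{\mathcal X}$ whose divisor is supported on the prime principal divisor $W$. So $mK_{\mathcal X}$ is Cartier. By adjunction and the grading, $mK_W$ is trivial.

The same argument shows that $mK_{\mathcal W}$ is Cartier. By inversion of adjunction, $W$ is klt and $\mathcal W$ is a special degeneration. By (Q5),
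$$\widehat{\rm vol}(W)\ge\widehat{\rm vol}(V)=\widehat{\rm vol}_V(\mathrm{wt}_\xi)=\widehat{\rm vol}_W(\mathrm{wt}_\xi).$$
So $(W,\xi)$ is K-semistable, and $(V,\xi)$ is its unique K-polystable degeneration.

The valuation $v$, and hence $W$, does not depend on the sequence $r_j$. So neither does $(V,\xi)$. By (Q5a), neither does the isometry class of $Y$.

Finally, suppose the germ is algebraic. Since $\operatorname{gr}_v$ is finitely generated of dimension $n$, the valuation $v$ is Abhyankar, hence quasi-monomial. By (Q5c) it is the minimizer of the normalized volume. Its scale is fixed by the condition that $\mathrm{wt}_\xi$ has log discrepancy $n$, which follows from the Ricci-flat equation. ∎

## 7. Proof of Theorem C

Identify $(X,x)$ with $(\mathcal C,o)$. Write $B_R=\{\rho<R\}$ and $\mathcal A=\operatorname{Aut}(\mathcal C,\xi)$.

### Step 1: charts at small scales

By Theorem B and (Q5), $v=\mathrm{wt}_\xi$ and $W=\mathcal C\cong V$. In Step 3 of Section 6, take $P_d$ to be the space of homogeneous functions of degree $d$ on $\mathcal C$. After a fixed change of basis, $g_j\mathcal C\to\mathcal C$ and $f^\infty:Y\to\mathcal C$ is an isometry.

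The orbit map is open onto the orbit, so $g_j=h_ja_j^{-1}$ with $h_j\to1$ and $a_j\in\mathcal A$. Thus every sequence $r_j\to0$ has a subsequence along which
$$r_j^{-1}d(x,a_j(\cdot))\to\rho\ \text{ in }C^0_{\rm loc}(\mathcal C),\qquad r_j^{-2}a_j^*\omega\to\omega_{\mathcal C}\ \text{ in }C^\infty_{\rm loc}(\mathcal C\setminus o). \tag{7.1}$$
By Lemma 5.3(a), these forms have potentials converging locally uniformly to $\rho^2/2$.

An *$\varepsilon$-chart* is a triple $(r,a,\phi)$, with $a\in\mathcal A$ and $\phi$ continuous on $B_1$, such that
$$B(x,r/2)\subset a(B_1)\subset B(x,2r),\qquad r^{-2}a^*\omega=i\partial\bar\partial\phi,\qquad\sup_{B_1}|\phi-\rho^2/2|\le\varepsilon .$$
We have shown that, for each $\varepsilon>0$, such charts exist at all sufficiently small scales.

Conversely, any sequence of $\varepsilon_j$-charts $(r_j,a_j',\phi_j)$ with $r_j,\varepsilon_j\to0$ satisfies (7.1). Indeed, the linear maps $a_j^{-1}a_j'$ send $B_1$ to sets between $B_{1/3}$ and $B_3$. So they subconverge in $\mathcal A$. The limit preserves $\omega_{\mathcal C}$ because $\phi_j\to\rho^2/2$.

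### Step 2: improvement of charts

Let $\mathcal P$ be the finite-dimensional space of real parts of elements of $\mathcal R_{\le2}$.

**Lemma 7.1.** There are $\alpha\in(0,\frac12)$ and $\lambda\in(0,\frac14)$ depending only on $\mathcal C$, and constants $K,\varepsilon_0>0$, with the following property. Let $(r,a,\phi)$ be an $\varepsilon$-chart with $\sqrt r\le\varepsilon\le\varepsilon_0$. Then there are $b\in\mathcal A$ and $h\in\mathcal P$, with $|b-1|+|h|\le K\varepsilon$, such that
$$\big(\lambda r,\ abD_\lambda,\ \lambda^{-2}(bD_\lambda)^*(\phi-h)\big)$$
is a $\lambda^\alpha\varepsilon$-chart.

*Proof.* Choose $\alpha$ so that $\mathcal C$ has no homogeneous harmonic function of degree in $(2,2+2\alpha]$. It suffices to prove the conclusion along a subsequence of any sequence of such charts with $\varepsilon_j\to0$, for $\lambda$ and $K$ independent of the sequence.

Put $\omega_j=i\partial\bar\partial\phi_j$, $\psi_j=\phi_j-\rho^2/2$ and $F_j=\log(\omega_j^n/\omega_{\mathcal C}^n)$. We may take $\omega_{\mathcal C}^n=|\Omega|^{2/m}$, and $\mathcal A$ multiplies this measure by constants. So $F_j=F_0\circ a_j+\mathrm{const}$. By Theorem A(1), the gradient of $F_j$ and its oscillation on $B_1$ are $O(r_j)=o(\varepsilon_j)$. We have
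$$i\partial\bar\partial\psi_j\wedge\sum_{k=0}^{n-1}\omega_j^k\wedge\omega_{\mathcal C}^{n-1-k}=(e^{F_j}-1)\,\omega_{\mathcal C}^n. \tag{7.2}$$
Integrating against a cutoff supported in an annulus gives $F_j=O(\varepsilon_j)$. By (7.1) and Schauder estimates, $\psi_j/\varepsilon_j$ subconverges in $C^2_{\rm loc}(B_1\setminus o)$ to a function $\psi$ with $|\psi|\le1$ and constant Laplacian. In particular $\psi$ is continuous at $o$.

The convergence is also uniform near $o$. Indeed, comparing $\phi_j$ on $B_\delta$ with $(1\pm C\varepsilon_j)\rho^2/2+\mathrm{const}$ gives
$$\sup_{B_\delta}|\psi_j/\varepsilon_j-\psi(o)|\le\sup_{\partial B_\delta}|\psi_j/\varepsilon_j-\psi(o)|+C\delta^2 .$$

By separation of variables and (Q6),
$$|\psi-h-q|\le K_0\rho^{2+2\alpha}\quad\text{on }B_{1/2}.$$
Here $h\in\mathcal P$, and $q$ is homogeneous of degree $2$ with $\nabla q\in\operatorname{Lie}\mathcal A$. The function $q$ includes the multiple of $\rho^2$ that accounts for $\Delta\psi$. The constant $K_0$ and the bounds on $h$ and $q$ depend only on $\mathcal C$.

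Put $b_j=\exp(-\frac12\varepsilon_j\nabla q)$. Then $b_j^*(\rho^2/2)=\rho^2/2-\varepsilon_jq+O(\varepsilon_j^2)$. Hence on $B_1$,
$$\big|\lambda^{-2}(b_jD_\lambda)^*(\phi_j-\varepsilon_jh)-\rho^2/2\big|\le(K_0\lambda^{2\alpha}+o(1))\,\varepsilon_j .$$
Choose $\lambda$ with $K_0\lambda^\alpha\le1/2$. The required inclusions of balls follow from (7.1). ∎

### Step 3: iteration

Start from an $\varepsilon_0$-chart $(r,a,\phi_0)$ with $r\le\varepsilon_0^2$. Since $\alpha<1/2$, Lemma 7.1 can be applied indefinitely. It gives $b_k$ and $h_k$ with $|b_k-1|+|h_k|\le C\lambda^{k\alpha}$.

The products $c_k=b_0\cdots b_{k-1}$ converge to some $c\in\mathcal A$, with $|c_k-c|\le C\lambda^{k\alpha}$. The $k$-th potential is
$$\phi_k=\lambda^{-2k}(c_kD_\lambda^k)^*(\phi_0-H_k),\qquad H_k=\sum_{i<k}\lambda^{2i}\,h_i\circ(c_iD_\lambda^i)^{-1}.$$
Elements of $\mathcal P$ have degree at most $2$. So for $i\ge k$, the $i$-th summand is $O(\lambda^{i\alpha}\lambda^{2k})$ on $B_{C\lambda^k}$. Thus $H_k$ converges to some $H\in\mathcal P$, and
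$$c^*(\phi_0-H)-\rho^2/2=O(\lambda^{k(2+\alpha)})\quad\text{on }B_{\lambda^k/2}.$$
With $\Phi=acD_{1/r}$ we obtain $\Phi^*\omega=\omega_{\mathcal C}+i\partial\bar\partial\psi$, where $\psi=O(\rho^{2+\alpha})$.

It remains to estimate derivatives. Applying (7.1) to the charts just constructed shows that $\omega_s=s^{-2}(\Phi D_s)^*\omega$ converges smoothly to $\omega_{\mathcal C}$ on fixed annuli as $s\to0$. The function $\log(\Phi^*\omega^n/\omega_{\mathcal C}^n)$ therefore vanishes at $o$. It is Lipschitz, so $F_s=\log(\omega_s^n/\omega_{\mathcal C}^n)$ is $O(s)$ on fixed annuli.

Since $\Delta_{\omega_s}F_s=-Ss^2$, Schauder estimates give $F_s=O(s)$ in every $C^k$. The linear equation (7.2) then gives $s^{-2}D_s^*\psi=O(s^\alpha)$ in every $C^k$ on a fixed annulus. This is the estimate of Theorem C. ∎

## References

- [AH] L. Ambrosio, S. Honda, *Local spectral convergence in RCD\*(K,N) spaces*, Nonlinear Anal. 177 (2018).
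- [An] M. Anderson, *Convergence and rigidity of manifolds under Ricci curvature bounds*, Invent. Math. 102 (1990).
- [AS] C. Arezzo, C. Spotti, *On cscK resolutions of conically singular cscK varieties*, J. Funct. Anal. 271 (2016).
- [BBEGZ] R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Kähler–Einstein metrics and the Kähler–Ricci flow on log Fano varieties*, J. Reine Angew. Math. 751 (2019).
- [BGHZ] C. Brena, N. Gigli, S. Honda, X. Zhu, *Weakly non-collapsed RCD spaces are strongly non-collapsed*, J. Reine Angew. Math. 794 (2023).
- [BJT] S. Boucksom, M. Jonsson, A. Trusiani, *Weighted extremal Kähler metrics on resolutions of singularities*, arXiv, 2024.
- [BL] H. Blum, Y. Liu, *The normalized volume of a singularity is lower semicontinuous*, J. Eur. Math. Soc. 23 (2021).
- [BNS] E. Bruè, A. Naber, D. Semola, *Boundary regularity and stability for spaces with Ricci bounded below*, Invent. Math. 228 (2022).
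- [BWN] R. Berman, D. Witt Nyström, *Complex optimal transport and the pluripotential theory of Kähler–Ricci solitons*, arXiv:1401.8264.
- [CC] X. Chen, J. Cheng, *On the constant scalar curvature Kähler metrics (I)*, J. Amer. Math. Soc. 34 (2021).
- [CCHSTT] Y. Chen, S.-K. Chiu, M. Hallgren, G. Székelyhidi, T. D. Tô, F. Tong, *On Kähler–Einstein currents*, arXiv:2502.09825.
- [CMT] G. Carron, I. Mondello, D. Tewodrose, *Kato meets Bakry–Émery*, arXiv, 2023.
- [CS] S.-K. Chiu, G. Székelyhidi, *Higher regularity for singular Kähler metrics*, Duke Math. J. 172 (2023).
- [De] J.-P. Demailly, *Complex analytic and differential geometry*, Chapter VIII.
- [DG] G. De Philippis, N. Gigli, *From volume cone to metric cone in the nonsmooth setting*, Geom. Funct. Anal. 26 (2016); *Non-collapsed spaces with Ricci curvature bounded from below*, J. Éc. polytech. Math. 5 (2018).
- [Do] S. Donaldson, *Stability, birational transformations and the Kähler–Einstein problem*, Surv. Differ. Geom. 17 (2012).
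- [DS] S. Donaldson, S. Sun, *Gromov–Hausdorff limits of Kähler manifolds and algebraic geometry*, I, Acta Math. 213 (2014); II, J. Differential Geom. 107 (2017).
- [EGZ] P. Eyssidieux, V. Guedj, A. Zeriahi, *Singular Kähler–Einstein metrics*, J. Amer. Math. Soc. 22 (2009).
- [EKS] M. Erbar, K. Kuwada, K.-T. Sturm, *On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces*, Invent. Math. 201 (2015).
- [FHX] Y. Fang, J. Han, M. Xia, *The envelope property for unibranch projective varieties*, Appendix A, arXiv:2611.26301.
- [FL] F. T.-H. Fong, J. Liu, *Gromov–Hausdorff convergence of constant scalar curvature Kähler metrics near the canonical class*, arXiv:2610.21934.
- [GMS] N. Gigli, A. Mondino, G. Savaré, *Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows*, Proc. Lond. Math. Soc. 111 (2015).
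- [GPSS] B. Guo, D. H. Phong, J. Song, J. Sturm, *Sobolev inequalities on Kähler spaces*, arXiv:2311.00221.
- [GSS] B. Guo, J. Song, J. Sturm, *Ricci entropy, RCD structures and Kähler spaces*, arXiv:2609.28986.
- [GZ] V. Guedj, A. Zeriahi, *Stability of solutions to complex Monge–Ampère equations in big cohomology classes*, Math. Res. Lett. 19 (2012).
- [HaS] M. Haiman, B. Sturmfels, *Multigraded Hilbert schemes*, J. Algebraic Geom. 13 (2004).
- [Ho] S. Honda, *Bakry–Émery conditions on almost smooth metric measure spaces*, Anal. Geom. Metr. Spaces 6 (2018).
- [HS] H.-J. Hein, S. Sun, *Calabi–Yau manifolds with isolated conical singularities*, Publ. Math. IHÉS 126 (2017).
- [Kl] J. J. Klemmensen, *A Liouville theorem and $C^\alpha$-estimate for Calabi–Yau cones*, arXiv:2502.02361.
- [Li] C. Li, *Notes on weighted Kähler–Ricci solitons and application to Ricci-flat Kähler cone metrics*, arXiv:2107.02088.
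- [Liu] Yaxiong Liu, *Existence of singular cscK metrics on klt varieties*, arXiv:2611.40313.
- [LS] G. Liu, G. Székelyhidi, *Gromov–Hausdorff limits of Kähler manifolds with Ricci curvature bounded below*, I, Geom. Funct. Anal. 32 (2022); II, Comm. Pure Appl. Math. 74 (2021).
- [LT] G. La Nave, G. Tian, *A continuity method to construct canonical metrics*, Math. Ann. 365 (2016).
- [LWX] C. Li, X. Wang, C. Xu, *Algebraicity of the metric tangent cones and equivariant K-stability*, J. Amer. Math. Soc. 34 (2021).
- [LX] C. Li, C. Xu, *Stability of valuations: higher rational rank*, Peking Math. J. 1 (2018).
- [PT] C.-M. Pan, T. D. Tô, *Weighted cscK metrics on Kähler varieties*, arXiv, 2024.
- [PTT] C.-M. Pan, T. D. Tô, A. Trusiani, *Singular cscK metrics on smoothable varieties*, arXiv, 2023.
- [Sa] O. Savin, *Small perturbation solutions for elliptic equations*, Comm. Partial Differential Equations 32 (2007).
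- [Sh] B. Shiffman, *On the removal of singularities of analytic sets*, Michigan Math. J. 15 (1968).
- [Sz] G. Székelyhidi, *Singular Kähler–Einstein metrics and RCD spaces*, arXiv, 2024.
- [Wa] Y. Wang, *On the $C^{2,\alpha}$ regularity of the complex Monge–Ampère equations*, Math. Res. Lett. 19 (2012).
- [XZ] C. Xu, Z. Zhuang, *Uniqueness of the minimizer of the normalized volume function*, Camb. J. Math. 9 (2021).
- [Zh] J. Zhang, *On polynomial convergence to tangent cones for singular Kähler–Einstein metrics*, arXiv:2407.07382.
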